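\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,yhmath}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{rmk}[defn]{Remark}

\newcommand{\G}{\mathbb G}
\newcommand{\bX}{\mathbf X}\newcommand{\bU}{\mathbf U}\newcommand{\bV}{\mathbf V}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\fg}{\fr g}\newcommand{\fq}{\fr q}\newcommand{\fm}{\fr m}
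\newcommand{\uo}{\fr u^\circ}
\newcommand{\tD}{\widetilde{\cD}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\Loc}{Loc}\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\End}{End}
\newcommand{\be}{\begin{enumerate}[(a)]}\newcommand{\ee}{\end{enumerate}}

\begin{document}

\title[Localisation of admissible representations]{Localisation of arbitrary admissible locally analytic representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We extend the Beilinson--Bernstein equivalence for admissible locally analytic representations of $p$-adic reductive groups to singular infinitesimal characters, and to representations that have no infinitesimal character.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fix a finite extension $L$ of $\mathbb Q_p$, a complete non-archimedean field extension $K$ of $L$, and an open subgroup $G$ of the group of $L$-points of a connected reductive $L$-group. Write $\G$ for the base change of this algebraic group to $K$, $\fg$ for the Lie algebra of $\G$, and $Z$ for the centre of $U(\fg)$. Schneider and Teitelbaum \cite{ST} showed that admissible locally analytic $K$-representations of $G$ are dual to the objects of the category $\cC_G$ of coadmissible $D(G,K)$-modules. (They take $K$ discretely valued. For other $K$, our statements about representations should be read as statements about $\cC_G$.)

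When $\G$ is split and semisimple, Ardakov \cite{Ard} proved that the objects of $\cC_G$ with \emph{trivial} infinitesimal character are equivalent to coadmissible $G$-equivariant $\cD$-modules on the rigid analytic flag variety. Many representations of interest, such as the locally analytic vectors in completed cohomology, have no infinitesimal character at all; this obstacle is pointed out in \cite{Pan}. Our aim is to remove every condition on the action of $Z$.

Let $X$ be a flag variety of $\G$, full or partial, and let $\bX$ be its analytification. The nilradicals of the parabolic subalgebras parametrised by $X$ form a subbundle $\uo$ of $\cO_X\otimes\fg$. The quotient $\tD$ of $\cO_X\otimes U(\fg)$ by the ideal generated by $\uo$ is the sheaf of \emph{extended differential operators}. It has a central subalgebra $Z_X$, which is a finite flat extension of $Z$. In \S\ref{CatSect} we define the abelian category $\cC_{\bX/G}(\tD)$ of \emph{coadmissible $G$-equivariant $\tD$-modules} by a local condition on $\bX$, modelled on that of \cite{Ard}. There are adjoint functors
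\[ \Loc : \cC_G \rightleftarrows \cC_{\bX/G}(\tD) : \Gamma, \]
with unit $\eta$ and counit $\varepsilon$. A \emph{descent datum} on $\cM$ is a morphism $\theta:\cM\to\Loc\Gamma\cM$ such that
\[ \varepsilon_{\cM}\circ\theta=1 \qquad\text{and}\qquad \Loc(\Gamma\theta)\circ\theta=\Loc(\eta_{\Gamma\cM})\circ\theta . \]
Each $\Loc M$ has the descent datum $\Loc(\eta_M)$. Here is our main result.

\begin{MainThm}\label{AllReps} Localisation induces an equivalence of abelian categories
\[
\left\{\begin{array}{c}\text{all admissible}\\ \text{locally $L$-analytic}\\ \text{$K$-representations of $G$}\end{array}\right\}
\cong
\left\{\begin{array}{c}\text{coadmissible $G$-equivariant}\\ \text{$\tD$-modules on $\bX$}\\ \text{with a descent datum}\end{array}\right\}^{\mathrm{op}}.
\]
The coadmissible module attached to $(\cM,\theta)$ is $\{m\in\Gamma\cM:\theta(m)=1\otimes m\}$.
\end{MainThm}

Ben-Zvi and Nadler \cite{BN} found a description of this shape for the \emph{derived} category of $U(\fg)$-modules. Theorem \ref{AllReps} concerns the underived functor $\Loc$, which is not exact, and its commutative analogue is false (Remark \ref{Commutative}).

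Once an infinitesimal character is fixed, no descent datum is needed, even if the character is singular or is only a generalised one. Suppose that $\G$ is split, with Cartan subalgebra $\fr t$ and Weyl group $W$. A weight $\lambda\in\fr t^*$ determines maximal ideals $\fm_\lambda\subset Z$ and $\fq_\lambda\subset Z_X$. We normalise these so that the trivial representation corresponds to $\lambda=\rho$.

\begin{MainThm}\label{AnyChar} Every $W$-orbit in $\fr t^*$ contains a weight $\lambda$ with the following properties. The stabiliser of $\lambda$ is the Weyl group of a standard parabolic subgroup $P$, and for $X=\G/P$ and every $r\geq1$, taking global sections is an equivalence
\[ \{\cM\in\cC_{\bX/G}(\tD):\fq_\lambda^r\cM=0\}\ \cong\ \{M\in\cC_G:\fm_\lambda^rM=0\}. \]
\end{MainThm}

Every character of $Z$ is covered after a finite extension of $K$. The case $\lambda=\rho$, $r=1$ with $\G$ semisimple is the main theorem of \cite{Ard}.

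We deduce Theorem \ref{AnyChar} from a result about families, valid for every $X$. Let $\cC_G^+$ consist of the objects of $\cC_G$ equipped with an action of $Z_X$ by endomorphisms that extends the action of $Z$. Put
\[ \delta_k:=\prod_\alpha(\alpha^\vee+k)\in Z_X\qquad(k\geq0), \]
where $\alpha$ runs over the positive roots outside the Levi factor. An object of $\cC_G^+$ or $\cC_{\bX/G}(\tD)$ is \emph{dominant} if $\delta_k$ acts invertibly on it for all $k\geq1$, and \emph{regular dominant} if $\delta_0$ does too. It is \emph{negligible} if each of its Banach levels is killed by some product of the $\delta_k$ (Definition \ref{Negligible}).

\begin{MainThm}\label{Families} Consider the functor $\Gamma:\cC_{\bX/G}(\tD)\to\cC_G^+$.
\be
\item Dominant sheaves have no higher cohomology. The category of dominant objects of $\cC^+_G$ is equivalent to the quotient of the category of dominant sheaves by the kernel of $\Gamma$.
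\item $\Gamma$ is an equivalence between the categories of regular dominant objects.
\item $\Gamma$ induces an equivalence between the quotients of $\cC_{\bX/G}(\tD)$ and $\cC_G^+$ by their Serre subcategories of negligible objects.
\ee
\end{MainThm}

Localisation theorems for the trivial character were also proved by Huyghe, Patel, Schmidt and Strauch \cite{HPSS}; see also Fan \cite{Fan}. Sarrazola-Alzate \cite{SA} treats regular dominant algebraic weights, and Mathers \cite{Mat} treats regular dominant weights. As far as we know, all earlier equivalences for admissible representations fix a single regular infinitesimal character. For $U(\fg)$-modules, the use of partial flag varieties at singular characters is due to Bezrukavnikov, Mirkovi\'c and Rumynin \cite{BMR} and to Backelin and Kremnizer \cite{BK}. Generalised characters appear in \cite{BGi,BK}.

The method of \cite{AW13,Ard} begins by computing the cohomology of completed differential operators on a smooth integral model. We proceed differently. In \S\ref{AlgSect} we show that each Banach level of a coadmissible sheaf can be \emph{algebraised}: it determines, exactly and faithfully, a quasi-coherent $\tD$-module on the algebraic variety $X$ with the same cohomology. This reduces all three theorems to the algebra in \S\ref{Background}. It also shows that all cohomology groups of coadmissible equivariant sheaves are coadmissible, a result due to Bode \cite{Bode} for trivial $G$ and discretely valued $K$. From \cite{Ard} we use the foundational material, but not the localisation theorem.

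We note two limitations. Unlike coadmissibility, the descent datum in Theorem \ref{AllReps} is not local on $\bX$. Also, we do not prove an equivalence of derived categories.

The proofs work in the generality of \cite[Theorem 6.4.8]{Ard}, and without its hypotheses on $\G$. From now on, $K$ is any complete non-archimedean field of mixed characteristic $(0,p)$, with valuation ring $\cR$. The $K$-group $\G$ is connected and reductive, $G$ is a $p$-adic Lie group, and $\sigma:G\to\G(K)$ is a continuous homomorphism. The variety $X$ is a $\G$-variety that becomes isomorphic over $\overline K$ to $\G/P$ for a parabolic subgroup $P$. Numbered references to \cite{Ard} are to the arXiv version of August 2017.

\section{Algebraic background}\label{Background}

\subsection{Extended differential operators}\label{ExtSect}
Write $U:=U(\fg)$. The derivative of the $\G$-action makes $\cO_X\otimes U$ a sheaf of rings. Let $\fr p^\circ\subset\cO_X\otimes\fg$ be the bundle of stabilisers and $\uo$ its bundle of nilradicals. Both are normalised by $\fg$ and commute with $\cO_X$. Set
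\[ \tD:=(\cO_X\otimes U)/\uo(\cO_X\otimes U),\qquad Z_X:=\Gamma(X,U(\fr p^\circ/\uo))^{\G}. \]
Then $Z_X$ is central in $\tD$. All $\tD$-modules on $X$ will be quasi-coherent over $\cO_X$.

Over $\overline K$, choose a maximal torus in $P$, with Lie algebra $\fr t$. Choose positive roots $\Phi^+$ containing the roots of $\fg/\fr p$. Let $\fr l$, $\Phi_P$ and $W_P$ be the Lie algebra, root system and Weyl group of the Levi factor. We identify $Z$ with $S(\fr t)^W$, and $Z_X=Z(\fr l)$ with $S(\fr t)^{W_P}$, so that $z$ acts on a module of highest weight $\mu$ by $z(\mu+\rho)$. The map $Z\to\tD$ is then the inclusion $Z\subset Z_X$, which is finite and faithfully flat. The elements
\[ \delta_k=\prod_{\alpha\in\Phi^+\setminus\Phi_P}(\alpha^\vee+k) \]
do not depend on these choices, so they are defined over $K$. We will use the known isomorphism
\begin{equation}\label{GlobalD} U^+:=U\otimes_ZZ_X\ \cong\ \Gamma(X,\tD). \end{equation}
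It is obtained in \cite[\S4]{BK} by passing to associated graded rings and applying \cite[Lemma 3.2]{BK}. It extends to reductive $K$-groups by base change and by splitting off the centre of $\fg$. We write
\[ \Delta:=\tD\otimes_U-\qquad\text{and}\qquad\Delta^+:=\tD\otimes_{U^+}-. \]

\subsection{Localisation at dominant primes}
A prime ideal $\fq$ of $Z_X$ is \emph{dominant} if $\delta_k\notin\fq$ for all $k\geq1$. It is \emph{regular dominant} if also $\delta_0\notin\fq$.

\begin{rmk}\label{Order} Any field $\Omega$ of characteristic zero has a total order, as a $\mathbb Q$-vector space, with $1>0$. Given such an order, each $W$-orbit of $\Omega$-valued weights contains a $\lambda$ with $\lambda(\alpha^\vee)\geq0$ for all $\alpha\in\Phi^+$. The same holds for $W_P$ and $\Phi^+\cap\Phi_P$. In particular, every maximal ideal of $Z$ lies under a dominant prime of $Z_X$.
\end{rmk}

The next result is the argument of \cite{BB,BK}, carried out at a prime ideal instead of a character.

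\begin{prop}\label{DomPrime} Let $\fq$ be a dominant prime, $\cF$ a $\tD$-module and $M$ a $U^+$-module.
\be
\item $H^i(X,\cF)_\fq=0$ for all $i>0$.
\item The unit $M\to\Gamma\Delta^+M$ becomes an isomorphism after localising at $\fq$.
\item If $\fq$ is regular dominant, so does the counit $\Delta^+\Gamma\cF\to\cF$.
\ee
\end{prop}
\begin{proof}
By faithfully flat base change we may assume $K=\overline K$. Let $\lambda$ be a weight lying over $\fq$, with values in an algebraic closure of the residue field of $\fq$. By Remark \ref{Order}, after moving $\lambda$ by $W_P$ we have $\lambda(\alpha^\vee)\notin\{-1,-2,\ldots\}$ for every $\alpha\in\Phi^+$. Therefore $w\lambda-\lambda$ is never a non-empty sum of positive roots \cite[\S3.5]{Hum}.

Let $E$ be an equivariant vector bundle on $X$. For $z\in Z$, define
\[ f_E(T):=\prod_\nu\bigl(T-z(\,\cdot+\nu)\bigr)\in Z_X[T], \]
where $\nu$ runs over the weights of the fibre of $E$, with multiplicity. Let $z$ act diagonally on $E\otimes\cF$, and let the coefficients act on $\cF$. We claim that $f_E(z)$ kills $E\otimes\cF$. By filtering $E$, we may assume that its fibre $E_0$ is irreducible. Then $E\otimes\cF$ is a $\tD$-module, so $z$ acts through $U(\fr p^\circ/\uo)$. Now $f_E(z)$ acts through an invariant section of $\End(E)\otimes U(\fr p^\circ/\uo)$. Its value in $\End(E_0)\otimes U(\fr l)$ is zero by Kostant's theorem (\cite[Theorem 5.1]{Kos}, \cite[Theorem 2.5]{BGe}). This proves the claim.

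Let $\mu$ be a character of $P$ such that $\cO(\mu)$ is ample. Then $V:=\Gamma(X,\cO(\mu))$ is irreducible of highest weight $\mu$. Below, $\nu$ runs over the weights of $V$ other than $\mu$.

(a) Consider the sequence $0\to\cO\to V^*\otimes\cO(\mu)\to E\to0$. The weights of $E$ are the $\mu-\nu$, and $\lambda+\mu-\nu\notin W\lambda$. Since $K$ is infinite, there is $z\in Z$ with $z(\lambda)\neq z(\lambda+\mu-\nu)$ for all $\nu$. The operator $f_E(z)$ maps $V^*\otimes\cF(\mu)$ into $\cF$, and acts on $\cF$ by an element $s\in Z_X\setminus\fq$. Hence $s$ kills the kernel of
\[ H^i(X,\cF)\to V^*\otimes H^i(X,\cF(\mu)). \]
Any class in $H^i(X,\cF)$ comes from a coherent $\cO_X$-submodule. By Serre vanishing it lies in this kernel for suitable $\mu$.

(b) By (a), the functor $M\mapsto(\Gamma\Delta^+M)_\fq$ is right exact. It commutes with direct sums, so the assertion follows from \eqref{GlobalD}.

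(c) By (a), (b) and the triangle identity, $\Gamma(-)_\fq$ kills the kernel and cokernel of the counit. So it suffices to show that $\Gamma(\cF)_\fq=0$ implies $\cF_\fq=0$.

The stabiliser of $\lambda$ is generated by reflections, so it lies in $W_P$ because $\delta_0(\lambda)\neq0$. Suppose $w(\lambda+\nu)=\lambda+\mu$. Then $w\lambda-\lambda=\mu-w\nu$ is a sum of positive roots, hence zero. So $w\in W_P$ and $\nu=w^{-1}\mu=\mu$, a contradiction. We may therefore choose $z\in Z$ with $z(\lambda+\mu)\neq z(\lambda+\nu)$ for all $\nu$.

Let $E'$ be the kernel of $V\otimes\cO\to\cO(\mu)$. The operator $f_{E'}(z)$ on $V\otimes\cF$ factors through a map $\cF(\mu)\to V\otimes\cF$. The composite of this map with the projection to $\cF(\mu)$ is multiplication by an element of $Z_X\setminus\fq$, acting through $\cF$. Hence $\Gamma(\cF_\fq(\mu))=0$ for all such $\mu$, and so $\cF_\fq=0$.
\end{proof}

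\subsection{Descent for $U(\fg)$-modules}
Although $\Delta$ is not exact, it preserves those kernels that matter for descent.

\begin{prop}\label{AlgDescent} Let $\varphi:M\to N$ be a map of $U$-modules.
\be
\item If $\Delta\varphi$ is an isomorphism, then so is $\varphi$.
\item Suppose there is a $\tD$-linear map $t:\Delta N\to\Delta M$ with $\Delta\varphi\circ t\circ\Delta\varphi=\Delta\varphi$. Then $0\to\Delta(\ker\varphi)\to\Delta M\to\Delta N$ is exact.
\ee
\end{prop}
\begin{proof}
For a dominant prime $\fq$, consider the exact functor $F_\fq:=(Z_X)_\fq\otimes_Z-$. By Remark \ref{Order} and faithful flatness, a complex of $Z$-modules is exact if it is exact after applying every $F_\fq$. Since $\Delta M=\Delta^+(Z_X\otimes_ZM)$, Proposition \ref{DomPrime}(b) gives a natural isomorphism $F_\fq M\cong(\Gamma\Delta M)_\fq$. This proves (a).

In (b), put $\psi:=F_\fq\varphi$. The map $t$ induces a $U$-linear map $t'$ with $\psi t'\psi=\psi$. So $\ker\psi=F_\fq(\ker\varphi)$ is the image of the idempotent $1-t'\psi$, and every additive functor preserves this kernel. Apply $Y\otimes_U-$, where $Y$ is a right $U$-module. This functor commutes with $F_\fq$, because $Z$ is central. Therefore
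\[ 0\to Y\otimes_U\ker\varphi\to Y\otimes_UM\to Y\otimes_UN \]
is exact after applying every $F_\fq$, and hence is exact. Now let $Y$ be the module of sections of $\tD$ over an affine open subset.
\end{proof}

\begin{rmk}\label{Commutative} The commutative counterpart of $\Delta$ is pullback along the Grothendieck--Springer map $\widetilde\fg\to\fg$, and this functor is not even faithful. Let $\fg=\fr{sl}_2$, with coordinates $e,f,h$. On each of the two standard charts of $\widetilde\fg$, one coordinate lies in the ideal generated by the other two, so $efh\in(e^2,f^2,h^2)$ there. Thus multiplication by $efh$ on $K[e,f,h]/(e^2,f^2,h^2)$ is a non-zero map whose pullback is zero.
\end{rmk}

\section{Coadmissible equivariant modules}

We use the theory of Fr\'echet--Stein algebras from \cite[\S3]{ST}. In particular, if $M$ is coadmissible over $B=\varprojlim B_n$, then $M=\varprojlim M_n$ for $M_n:=B_n\otimes_BM$. The functor $M\mapsto M_n$ is exact, and $\varprojlim^1M_n=0$.

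\subsection{The algebra $A(H)$}
Let $H$ be a compact open subgroup of $G$. Choose an $H$-stable free $\cR$-lattice $\cL\subset\fg$ with $[\cL,\cL]\subseteq p^2\cL$. We take it so small that $\exp$ identifies the associated polydisc with an affinoid subgroup of $\G^{\mathrm{rig}}$. Choose a descending chain of open normal subgroups $H_n$ of $H$, with trivial intersection, such that $\sigma(H_n)\subseteq\exp(p^{n+2}\cL)$.

Let $U_n:=\widehat{U(p^n\cL)}\otimes_\cR K$. The exponential series, evaluated at $\log\sigma(h)$, defines a homomorphism $\beta_n:H_n\to U_n^\times$. This is an $H$-equivariant trivialisation in the sense of \cite[\S2.2]{Ard}. Define
\[ A_n:=(U_n\rtimes H)/(h-\beta_n(h):h\in H_n),\qquad A(H):=\varprojlim A_n. \]
Then $A_n$ is a crossed product of $U_n$ with the finite group $H/H_n$, and $U\rtimes H$ has dense image in it. Different choices give interleaved systems. For an open subgroup $H'\leq H$ we may use the same $\cL$ and $H_n$ when $n$ is large, and then $A_n=A_n(H')\otimes_{K[H']}K[H]$. The algebra $A(H)$ is Fr\'echet--Stein, by the case of a point in Proposition \ref{Local} below.

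\begin{defn} An object of $\cC_G$ is a $U\rtimes G$-module $M$ with a Fr\'echet topology, such that $G$ acts by continuous operators and the action of $U\rtimes H$ extends to a coadmissible $A(H)$-module structure inducing this topology. Morphisms are continuous $U\rtimes G$-linear maps.
\end{defn}

The choice of $H$ is immaterial. If $\G$ is semisimple, then $A(H)$ is the algebra $\wideparen U(\fg,H)$ of \cite[Definition 6.2.7]{Ard}.

In the setting of the introduction we have $A(H)=D(H,K)$. Indeed, let $N$ be an open normal $L$-uniform subgroup of $H$, with associated $\cR$-Lie algebra $\cL_N$. Then $D(N,K)$ is the inverse limit of the crossed products of $\widehat{U(p^n\cL_N)}\otimes K$ with $N/N^{p^n}$, by \cite[Corollary 6.5.4 and Theorem 6.5.11]{Ard}. These two results involve only $N$, and make no use of the centre of $\fg$. The resulting system is interleaved with ours. So in that setting $\cC_G$ is the category of coadmissible $D(G,K)$-modules.

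Declaring $\fg$ primitive and $H$ grouplike makes $A_n$ a cocommutative Banach Hopf algebra. So the completed tensor product of two Banach $A_n$-modules is again one. For a Banach $A_n$-module $B$, the map
\begin{equation}\label{Hopf} A_n\hot B\longrightarrow B\hot A_n,\qquad a\otimes b\mapsto a_{(1)}b\otimes a_{(2)} \end{equation}
is an isomorphism of left $A_n$-modules, where the action on the target is diagonal. Its inverse is $b\otimes a\mapsto a_{(2)}\otimes S(a_{(1)})b$, where $S$ is the antipode.

\subsection{The algebras $A(\bU,H)$}
\begin{lem}\label{Taylor} Let $\bU\subseteq\bX$ be an affinoid open subset, and let $E$ be a $\G$-equivariant vector bundle on $X$. The stabiliser $G_\bU$ is open in $G$. If $H\leq G_\bU$, then for large $n$ the actions of $\fg$ and $H$ make $E(\bU)$ a Banach $A_n$-module.
\end{lem}
\begin{proof} Let $\mathbf B_m$ be the affinoid subgroup corresponding to $p^m\cL$. The preimage of $\bU$ under the action map $\mathbf B_0\times\bU\to\bX$ is an admissible open subset containing $\{1\}\times\bU$. So it contains $\mathbf B_m\times\bU$ for some $m$, by \cite[Lemma 2.3]{Kis}. Hence $G_\bU$ is open, and we have a coaction $E(\bU)\to\cO(\mathbf B_m)\hot E(\bU)$. Its Taylor expansion shows that $\exp(x)$ acts as $\sum x^k/k!$ for $x\in p^m\cL$. For large $n$ the elements of $p^n\cL$ act with norm at most $1$. Then $U_n$ acts, and each $h\in H_n$ acts as $\beta_n(h)$.
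\end{proof}

For $H\leq G_\bU$ and large $n$ we may therefore form the smash products
\[ S_n(\bU):=\cO(\bU)\hot U_n,\qquad A_n(\bU):=\cO(\bU)\hot A_n,\qquad A(\bU,H):=\varprojlim A_n(\bU). \]
Again $A_n(\bU)$ is a crossed product of $S_n(\bU)$ with $H/H_n$. For an $H$-stable affinoid subdomain $\bV\subseteq\bU$ and an $A_n(\bU)$-module $N$, it follows that
\begin{equation}\label{Forget} A_n(\bV)\otimes_{A_n(\bU)}N=S_n(\bV)\otimes_{S_n(\bU)}N. \end{equation}

\begin{prop}\label{Local} The following hold for all large $n$.
\be
\item $A_n(\bU)$ is Noetherian, and flat over $A_{n+1}(\bU)$. Thus $A(\bU,H)$ is Fr\'echet--Stein.
\item For a given $\bV$ as above, $A_n(\bV)$ is flat over $A_n(\bU)$.
\item For a given finite covering of $\bU$ by $H$-stable affinoid subdomains, the augmented \v Cech complex of \eqref{Forget} is exact for every finitely generated $N$.
\ee
\end{prop}
\begin{proof} Choose an affine formal model $\cB$ in $\cO(\bU)$, and take $n$ so large that $p^n\cL\cdot\cB\subseteq p^2\cB$. Then $\cB\otimes p^n\cL$ is a free $(\cR,\cB)$-Lie algebra whose bracket and anchor are divisible by $p^2$. Its completed enveloping algebra over $K$ is $S_n(\bU)$. A given affinoid subdomain is accessible for this Lie algebra when $n$ is large \cite[\S7.6]{AW19}. With $S_n$ in place of $A_n$, the assertions are therefore \cite[Corollary 4.1.10, Theorem 4.1.11, Theorem 4.2.8 and Proposition 4.2.10]{Ard}.

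Parts (b) and (c) follow by \eqref{Forget}. For (a), note that $A_n(\bU)$ is finite free over $S_n(\bU)$, hence Noetherian and flat over $S_{n+1}(\bU)$. Because $|H/H_{n+1}|$ is invertible, every $A_{n+1}(\bU)$-module is a direct summand of the module induced from its restriction to $S_{n+1}(\bU)$. So $A_n(\bU)$ is flat over $A_{n+1}(\bU)$. The transition maps clearly have dense image.
\end{proof}

Suppose $E(\bU)$ is a Banach $A_n$-module as in Lemma \ref{Taylor}, and $N$ is a finitely generated $A_n(\bU)$-module. Then $E(\bU)\otimes_{\cO(\bU)}N$ is an $A_n(\bU)$-module under the diagonal action. By \eqref{Hopf},
\[ E(\bU)\otimes_{\cO(\bU)}A_n(\bU)\cong A_n(\bU)\otimes_{\cO(\bU)}E(\bU). \]
By right exactness, tensoring with $E$ therefore preserves finite generation, and commutes with base change in both $\bU$ and $n$.

The Banach space $\cO(\bU)$ is of countable type, so $\cO(\bU)\hot-$ is exact on Banach spaces. Hence $A_n(\bU)\otimes_{A_n}M=\cO(\bU)\hot M$ for every finitely generated $A_n$-module $M$.

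\subsection{The category $\cC_{\bX/G}(\tD)$}\label{CatSect}
Let $N$ be a coadmissible $A(\bU,H)$-module. For an affinoid subdomain $\bV\subseteq\bU$, set
\[ \widetilde N(\bV):=\varprojlim S_n(\bV)\otimes_{S_n(\bU)}N_n. \]
This does not change when $H$ shrinks. By \eqref{Forget}, it is a coadmissible $A(\bV,H')$-module for every open subgroup $H'$ of $H\cap G_\bV$. By Proposition \ref{Local} and the vanishing of $\varprojlim^1$, $\widetilde N$ is an $H$-equivariant sheaf with no higher \v Cech cohomology on affinoids, and $N\mapsto\widetilde N$ is exact.

\begin{defn}
Let $\cM$ be a $G$-equivariant sheaf of $\cO_\bX\otimes U$-modules. Suppose $\cM(\bU)$ is given a Fr\'echet topology for each affinoid open $\bU$, so that the restriction maps and the maps $g:\cM(\bU)\to\cM(g\bU)$ are continuous.
\be
\item $\bU$ is \emph{good} for $\cM$ if, for some $H$, there is a continuous $H$-equivariant $\cO\otimes U$-linear isomorphism $\cM|_\bU\cong\widetilde N$, where $N$ is a coadmissible $A(\bU,H)$-module.
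\item $\cM$ is \emph{coadmissible} if $\bX$ has a finite covering by good affinoids.
\item $\cC_{\bX/G}(\cO\otimes U)$ is the category of coadmissible sheaves, with continuous equivariant $\cO\otimes U$-linear maps.
\item $\cC_{\bX/G}(\tD)$ is its full subcategory of sheaves killed by $\uo$.
\ee
\end{defn}

Subdomains and $G$-translates of good affinoids are good. By density, the $A(\bU,H)$-module structure on $\cM(\bU)$ for good $\bU$ is unique, and morphisms respect it. By the Open Mapping Theorem, the topology on the sections over any affinoid is the one induced from a finite good covering. Since $N\mapsto\widetilde N$ is exact, an affinoid which is good for the source and target of a morphism is good for its kernel and cokernel. So, as in \cite[\S3.7]{Ard}, both categories are abelian, and exactness can be tested on the underlying sheaves. The algebra $Z_X$ acts on each object of $\cC_{\bX/G}(\tD)$ by endomorphisms.

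\begin{rmk} Let $X$ be the full flag variety. The objects killed by $\fq_\rho$ are those killed by $\fr p^\circ$, which is the kernel of the anchor map. Let $\cB$ be an $H$-stable affine formal model in $\cO(\bU)$. For large $n$, the image $\mathcal J_n$ of $\cB\otimes p^n\cL$ in $\mathcal T(\bU)$ is an $H$-stable Lie lattice. The algebra $\widehat{U(\mathcal J_n)}\otimes K$ is the quotient of $S_n(\bU)$ by the closed ideal generated by $\fr p^\circ(\bU)$, and the trivialisations agree by Lemma \ref{Taylor}. So $\wideparen\cD(\bU,H)$ is the corresponding quotient of $A(\bU,H)$, and the objects killed by $\fq_\rho$ form the category $\cC_{\bX/G}$ of \cite{Ard}.
\end{rmk}

\section{Levelwise algebraisation}\label{AlgSect}

\subsection{Coherent systems}\label{Systems}
We first show that any finite affinoid covering of $\bX$ has a convenient refinement. The closure of $X$ in an anticanonical projective embedding over $\cR$ is a flat model of $X$. After an admissible blow-up, the covering comes from a formal open covering \cite[Lemma 4.4]{BL}. An open ideal contains a power of $p$, so this blow-up is algebraic. Refining further, we obtain the following data:
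\begin{itemize}
\item a flat projective $\cR$-scheme $\fr X$ of finite presentation, with generic fibre $X$;
\item a very ample line bundle $\cO(1)$ on $\fr X$, whose generic fibre is a power of the anticanonical bundle, and so is $\G$-equivariant;
\item a finite affine open covering $\{\fr U_j\}$ of the formal completion of $\fr X$, whose generic fibres $\bU_j$ refine the given covering;
\item global sections $s_j$ of $\cO(1)$ such that $s_j$ generates $\cO(1)$ on $\fr U_j$.
\end{itemize}
The affine sets $X_j:=\{s_j\neq0\}$ cover $X$. For a non-empty set $J$ of indices, write $\fr U_J$, $\bU_J$ and $X_J$ for the corresponding intersections, and put $\cB_J:=\cO(\fr U_J)$.

Let $H$ stabilise every $\bU_j$. Throughout \S\ref{AlgSect}, $n$ is so large that:
\begin{itemize}
\item $p^n\cL\cdot\cB_J\subseteq p^2\cB_J$ and $p^n\cL\cdot s_j\subseteq p\cB_js_j$;
\item Lemma \ref{Taylor} applies to $\cO$, $\cO(\pm1)$ and $\uo$ on each $\bU_J$;
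\item Proposition \ref{Local}(a,b) applies to the $\bU_J$.
\end{itemize}
Taking tensor products shows that $\cO(k)(\bU_J)$ is then a Banach $A_n$-module for \emph{all} $k\in\mathbb Z$.

\begin{defn} A \emph{coherent system} $\cN$ of level $n$ is a family of finitely generated $A_n(\bU_J)$-modules $N_J$, together with transitive isomorphisms
\[ A_n(\bU_{J'})\otimes_{A_n(\bU_J)}N_J\cong N_{J'}\qquad(J\subseteq J'). \]
Coherent systems form an abelian category $\Coh_n$. We write $H^i(\cN)$ for the cohomology of the alternating \v Cech complex of $\cN$. It is an $A_n$-module.
\end{defn}

The category $\Coh_n$ contains $\cQ_n:=(A_n(\bU_J))_J$ and is stable under the twists $\cN(k):=\cO(k)\otimes\cN$. Let $E$ be one of the bundles $\cO(k)$ or $\uo(k)$, and let $M$ be a finitely generated $A_n$-module. Then $E\hot M:=(E(\bU_J)\hot M)_J$ lies in $\Coh_n$. For example, $\cQ_n(k)=\cO(k)\hot A_n$.

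Let $\cS_J$ be the $p$-adic completion of $U(\cB_J\otimes p^n\cL)$, so that $\cS_J\otimes K=S_n(\bU_J)$. It is flat over $\cR$, and $\cS_J/p=(\cB_J/p)[y_1,\ldots,y_d]$ is commutative, where $d=\dim\fg$. By \cite[Theorem 4.1.4 and Proposition 4.1.6]{Ard}, every finitely generated $\cS_J$-module is $p$-adically complete and separated, and is finitely presented if it is $\cR$-torsion-free.

\begin{lem}\label{TorsFree} Let $J\subseteq J'$, and let $\Lambda$ be a finitely generated $\cR$-torsion-free $\cS_J$-module. Then $\cS_{J'}\otimes_{\cS_J}\Lambda$ is $\cR$-torsion-free.
\end{lem}
\begin{proof} Choose a resolution $F_\bullet\to\Lambda$ by finite free modules, and let $C_\bullet:=\cS_{J'}\otimes F_\bullet$. The complex $F_\bullet/p$ resolves $\Lambda/p$, and $\cS_{J'}/p$ is flat over $\cS_J/p$. So $H_1(C/p)=0$, which implies that $p$ is injective on $H_0(C)$.
\end{proof}

\subsection{The twists generate}
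The proof of the next result follows a familiar plan: find a lattice as in \cite[\S3.4]{Ber}, then reduce modulo $p$ as in \cite[\S5.3]{Ard}. We give the details, since $\fr X$ need not be smooth and $\cR$ need not be Noetherian.

\begin{prop}\label{Generate} Every $\cN\in\Coh_n$ is a quotient of $\cQ_n(-k)^r$ for some $k,r\geq0$.
\end{prop}
\begin{proof} By \eqref{Forget}, we may regard the $N_J$ as a compatible family of finitely generated $S_n(\bU_J)$-modules. A \emph{lattice} in $N_J$ will mean a finitely generated $\cS_J$-submodule spanning $N_J$ over $K$.

\emph{Step 1: there are lattices $\Lambda_J\subset N_J$ with $\cS_{J'}\otimes\Lambda_J=\Lambda_{J'}$ for all $J\subseteq J'$.}

Choose lattices $\Theta_i\subset N_i$. For $i\in J$ put $\Theta_{i,J}:=\cS_J\Theta_i$. This equals $\cS_J\otimes\Theta_i$ by Lemma \ref{TorsFree}. Choose $c\geq0$ with $p^c\Theta_{i,J}\subseteq\Theta_{j,J}$ whenever $i,j\in J$, and define
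\[ \Theta_J^\circ:=\{x\in N_J:\ x\text{ maps into }\Theta_{j,J\cup\{j\}}\text{ for every }j\}. \]
For $i\in J$ we have $p^c\Theta_{i,J}\subseteq\Theta_J^\circ\subseteq\Theta_{i,J}$. With $m:=2c+1$,
\[ \Theta^\circ_J/p^m\Theta_{i,J}=\ker\Bigl(\Theta_{i,J}/p^m\longrightarrow\bigoplus_jp^{-c}\Theta_{j,J\cup\{j\}}/\Theta_{j,J\cup\{j\}}\Bigr). \]
The source and target of this map are compatible with the flat base change $\cB_J/p^m\to\cB_{J'}/p^m$, because $\fr U_{J'}\cap\fr U_{J\cup\{j\}}=\fr U_{J'\cup\{j\}}$. So the kernel is compatible with it too. The same then holds for the cokernel of $p^{c+1}$ on this kernel, which is $\Theta_J^\circ/p^{c+1}\Theta_J^\circ$. These last modules therefore define a quasi-coherent sheaf on $\fr X\otimes\cR/p^{c+1}$.

This sheaf is the filtered union of its quasi-coherent subsheaves of finite type \cite[Tag 01PG]{Stacks}. Choose one of them, $\cG$, such that each $\cG(\fr U_i)$ contains the image of a finite generating set of $p^c\Theta_i$. Enlarge this generating set to a finite set $F_i\subset\Theta_i^\circ$ whose image generates $\cG(\fr U_i)$.

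Let $\Lambda_J$ be the $\cS_J$-module generated by the preimage of $\cG(\fr U_J)$ in $\Theta_J^\circ$. For $i\in J$, this preimage is $\cB_JF_i+p^{c+1}\Theta_J^\circ$. But
\[ p^{c+1}\Theta^\circ_J\subseteq p^c\Theta_{i,J}\subseteq\cS_JF_i. \]
So $\Lambda_J=\cS_JF_i$ for every $i\in J$, and Lemma \ref{TorsFree} completes Step 1.

\emph{Step 2: lifting sections.}

The modules $\Lambda_J/p$ define a finitely presented sheaf $\overline\Lambda$ on $(\fr X\otimes\cR/p)\times\mathbb A^d$. This is a finitely presented closed subscheme of a projective space over $\cR[y_1,\ldots,y_d]$. Serre's theorem holds over this ring \cite[Lemma 5.3.7]{Ard}. So for large $k$, the sheaf $\overline\Lambda(k)$ has no higher cohomology and is generated by finitely many global sections.

The submodule $\Lambda_J(k):=s_j^k\otimes\Lambda_J$ of $\cO(k)\otimes N_J$ does not depend on $j\in J$. It is open, and stable under $\cB_J$ and $p^n\cL$, hence stable under $\cS_J$. Modulo $p$, the lattice $p^n\cL$ acts only on the second factor. So the reductions of the $\Lambda_J(k)$ are the sections of $\overline\Lambda(k)$.

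The \v Cech complex $C$ of the $\Lambda_J(k)$ is $p$-adically complete and torsion-free, and $H^1(C/p)=0$. By successive approximation, $H^0(C)\to H^0(C/p)$ is surjective. Lift finitely many generating sections of $\overline\Lambda(k)$. By completeness, the lifts generate every $\Lambda_J(k)$ over $\cS_J$. They define a surjection $\cQ_n^r\to\cN(k)$ in $\Coh_n$, which we twist by $\cO(-k)$.
\end{proof}

\subsection{Cohomology of coherent systems}
\begin{lem}\label{Free} For $E$ and $M$ as in \S\ref{Systems}, restriction from $X_J$ to $\bU_J$ induces isomorphisms $H^i(X,E)\otimes M\cong H^i(E\hot M)$.
\end{lem}
\begin{proof} The \v Cech complex of $E$ on $\{\bU_j\}$ consists of Banach spaces of countable type. By rigid GAGA its cohomology is $H^*(X,E)$, which is finite dimensional. So its differentials have closed image. Closed subspaces of such Banach spaces have closed complements \cite[\S2.7]{BGR}. The complex is therefore homotopy equivalent to its cohomology by continuous maps, and we may apply $-\hot M$.
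\end{proof}

We will use the following standard principle twice. Suppose we have a morphism between two $\delta$-functors on $\Coh_n$, both of which vanish in large degrees. If it is an isomorphism on every $\cQ_n(k)$, then it is an isomorphism. This follows from Proposition \ref{Generate} by descending induction on the degree, proving first surjectivity and then injectivity.

\begin{prop}\label{Finite} Let $\cN\in\Coh_n$ and $\cN'\in\Coh_{n+1}$.
\be
\item Each $H^i(\cN)$ is finitely generated over $A_n$.
\item $H^i(\cN(k))=0$ for all $i>0$ and all large $k$.
\item The natural map $A_n\otimes_{A_{n+1}}H^i(\cN')\to H^i(\cQ_n\otimes_{\cQ_{n+1}}\cN')$ is an isomorphism.
\ee
\end{prop}
\begin{proof} By Lemma \ref{Free} and \eqref{Hopf},
\[ H^i(\cQ_n(k))=H^i(X,\cO(k))\otimes A_n\cong A_n\otimes H^i(X,\cO(k)). \]
This is a finite free $A_n$-module, and all three statements hold for twists of $\cQ_n$ and $\cQ_{n+1}$. Parts (a) and (b) follow by descending induction on $i$, using Proposition \ref{Generate} and the fact that $A_n$ is Noetherian. Both sides of (c) are $\delta$-functors by Proposition \ref{Local}(a), so the principle above applies.
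\end{proof}

\subsection{The algebraisation functor}
For $\cN\in\Coh_n$, the space $\Gamma_*(\cN):=\bigoplus_kH^0(\cN(k))$ is a graded module over $\bigoplus_{k\geq0}H^0(X,\cO(k))$, with a compatible action of $\fg$. Let $\cN^\alg$ be the associated quasi-coherent sheaf on $X$. The $\fg$-action extends to localisations by the Leibniz rule, so $\cN^\alg$ is an $\cO_X\otimes U$-module. Clearly $\cN(k)^\alg=\cN^\alg(k)$. Since $s_J:=\prod_{j\in J}s_j$ does not vanish on $\bU_J$, there are compatible $\cO(X_J)\otimes U$-linear maps
\[ c_J:\cN^\alg(X_J)\to N_J,\qquad m/s_J^k\mapsto s_J^{-k}\cdot m|_{\bU_J}. \]

\begin{thm}\label{GAGA} Let $\cN\in\Coh_n$.
\be
\item $(E\hot M)^\alg=E\otimes M$ for $E$ and $M$ as in \S\ref{Systems}, and the $c_J$ are the evident maps.
\item The $c_J$ induce isomorphisms $H^i(X,\cN^\alg)\cong H^i(\cN)$.
\item The functor $\cN\mapsto\cN^\alg$ is exact and faithful.
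\item An $\cO_X$-linear map from a quasi-coherent sheaf $\cG$ to $\cN^\alg$ is zero if its composite with each $c_j$ is zero.
\item If $\uo$ kills $\cN$, then $\cN^\alg$ is a $\tD$-module. The action of $Z_X\subset\tD$ on it is the one induced from $\cN$ by functoriality.
\ee
\end{thm}
\begin{proof} Part (a) follows from Lemma \ref{Free}, which gives $\Gamma_*(E\hot M)=\Gamma_*(E)\otimes M$.

By Proposition \ref{Finite}(b), $\Gamma_*$ takes a short exact sequence to one that is exact in large degrees. So algebraisation is exact, and the $c_J$ define a morphism of $\delta$-functors. This morphism is an isomorphism on each $\cQ_n(k)$, by (a) and Lemma \ref{Free}. This proves (b).

If $\cN^\alg=0$, then $H^0(\cN(k))=0$ for all $k$ by (b), so $\cN=0$ by Proposition \ref{Generate}. This completes the proof of (c).

In (d), a global section of $\cG(k)$ maps to an element of
\[ H^0(X,\cN^\alg(k))=H^0(\cN(k))\subseteq\prod_j\cO(k)\otimes N_j \]
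all of whose components vanish. Every section of $\cG$ over $X_j$ is $s_j^{-k}$ times such a global section, for some $k$. So the map is zero.

For (e), apply (d) first to the action map $\uo\otimes_{\cO_X}\cN^\alg\to\cN^\alg$, and then to the difference between the two actions of an element of $Z_X$.
\end{proof}

Now let $\cM$ be a coadmissible sheaf, and choose the data of \S\ref{Systems} so that each $\bU_j$ is good for $\cM$. One choice can be made to serve for finitely many sheaves at once. The modules $A_n(\bU_J)\otimes_{A(\bU_J,H)}\cM(\bU_J)$ form a coherent system $\cM_n$. The assignment $\cM\mapsto\cM_n$ is exact, and $\cM=0$ if $\cM_n=0$ for all large $n$. So a complex of coadmissible sheaves is exact if and only if its algebraisations are exact for all large $n$.

\begin{thm}\label{Proper} Each $H^i(\bX,\cM)$ is an object of $\cC_G$, and for large $n$ there are natural isomorphisms
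\[ A_n\otimes_{A(H)}H^i(\bX,\cM)\cong H^i(X,\cM_n^\alg). \]
\end{thm}
\begin{proof} Good affinoids are $\cM$-acyclic by Cartan's criterion. So $H^i(\bX,\cM)$ is computed by the \v Cech complex on $\{\bU_j\}$, which is the inverse limit of the \v Cech complexes of the $\cM_n$. The towers formed by the terms of these complexes have vanishing $\varprojlim^1$. By Proposition \ref{Finite}(a,c), the $H^i(\cM_n)$ are the levels of a coadmissible $A(H)$-module, so their $\varprojlim^1$ vanishes as well. Hence $H^i(\bX,\cM)=\varprojlim H^i(\cM_n)$ is coadmissible, and Theorem \ref{GAGA}(b) gives the displayed formula.

Refinement maps between good coverings are $A(H')$-linear for small $H'$. So the topology does not depend on the covering. An element $g\in G$ maps the \v Cech complex on $\{\bU_j\}$ to that on $\{g\bU_j\}$. This map is semilinear over the topological isomorphism $A(H)\cong A(gHg^{-1})$. Therefore $g$ acts continuously on $H^i(\bX,\cM)$.
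\end{proof}

\section{The localisation theorems}

\subsection{The localisation functors}
Let $M\in\cC_G$ and let $E$ be an equivariant vector bundle. The rule
\[ \bU\mapsto E(\bU)\hot M=\varprojlim E(\bU)\hot M_n, \]
with the diagonal actions of $\fg$ and $G$, defines a coadmissible sheaf $E\hot M$. Every affinoid is good for it.

\begin{defn}
\be
\item For $M\in\cC_G$, let $\Loc M$ be the cokernel of the morphism
\[ \uo\hot M\to\cO\hot M,\qquad\Bigl(\sum f_i\otimes x_i\Bigr)\otimes m\mapsto\sum f_i\otimes x_im. \]
\item For $M\in\cC_G^+$, let $\Loc^+M$ be the largest quotient of $\Loc M$ on which the actions of $Z_X$ through $\tD$ and through $M$ agree.
\ee
\end{defn}

Both sheaves lie in $\cC_{\bX/G}(\tD)$. For the second, note that $Z_X$ is a finitely generated algebra, so $\Loc^+M$ is the cokernel of a morphism $(\Loc M)^r\to\Loc M$.

\begin{prop}\label{Dictionary} The functors $\Loc$ and $\Loc^+$ are left adjoint to $\Gamma$, regarded as a functor to $\cC_G$ and to $\cC_G^+$ respectively. For large $n$ there are natural isomorphisms
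\[ (\Loc M)_n^\alg\cong\Delta M_n,\qquad(\Loc^+M)_n^\alg\cong\Delta^+M_n,\qquad(\Gamma\cM)_n\cong\Gamma(\cM_n^\alg). \]
Under these, the units and counits correspond to the algebraic ones.
\end{prop}
\begin{proof} Let $\bU$ be good for $\cM$. The restriction map $\Gamma\cM\to\cM(\bU)$ is $A(H)$-linear for small $H$. At each level it goes from a finitely generated module to a Banach module, so it is continuous. A morphism $M\to\Gamma\cM$ therefore extends uniquely to continuous $\cO(\bU)$-linear maps $\cO(\bU)\hot M\to\cM(\bU)$. These glue to a morphism of coadmissible sheaves, which factors through $\Loc M$ because $\uo$ kills $\cM$. It factors through $\Loc^+M$ precisely when the original map is $Z_X$-linear. Restriction to $1\otimes M$ is the inverse construction. This proves the adjunctions.

By Theorem \ref{GAGA}(a,d), the map $\uo\hot M_n\to\cO\hot M_n$ algebraises to the map $\uo\otimes M_n\to\cO_X\otimes M_n$ given by the same formula. The cokernel of the latter is $\Delta M_n$. Exactness now gives the first isomorphism, and Theorem \ref{GAGA}(e) gives the second. The third is Theorem \ref{Proper}. On both sides, the unit is $m\mapsto1\otimes m$ and the counit is $f\otimes m\mapsto fm$. They correspond by Theorem \ref{GAGA}(b,d).
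\end{proof}

\subsection{Representations without an infinitesimal character}
\begin{thm}\label{Comonadic} The functor $\Loc$ is an equivalence between $\cC_G$ and the category of objects of $\cC_{\bX/G}(\tD)$ equipped with a descent datum.
\end{thm}
\begin{proof} The target is the category of coalgebras for the comonad $\Loc\circ\Gamma$, and $\cC_G$ has equalisers. By Beck's theorem \cite[VI.7]{ML}, it suffices to check two things. First, $\Loc$ reflects isomorphisms. Second, it preserves the equaliser of any pair $f,g:M\to N$ whose image has a split equaliser.

If $\Loc\varphi$ is an isomorphism, then so is $\Delta\varphi_n$ for all large $n$, by Proposition \ref{Dictionary}. Each $\varphi_n$ is then an isomorphism by Proposition \ref{AlgDescent}(a), and hence so is $\varphi$.

Now suppose that $e:\mathcal E\to\Loc M$ is a split equaliser of $\Loc f$ and $\Loc g$. So there are morphisms $s:\Loc M\to\mathcal E$ and $t:\Loc N\to\Loc M$ with $t\circ\Loc f=1$ and $t\circ\Loc g=es$. Put $\varphi:=f-g$. Since $\Loc\varphi\circ e=0$, we have
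\[ \Loc\varphi\circ t\circ\Loc\varphi=\Loc\varphi\circ(1-es)=\Loc\varphi. \]
Algebraising at level $n$ gives $\Delta\varphi_n\circ t_n^\alg\circ\Delta\varphi_n=\Delta\varphi_n$. Also $(\ker\varphi)_n=\ker\varphi_n$. By Proposition \ref{AlgDescent}(b), the sequence
\[ 0\to\Loc(\ker\varphi)\to\Loc M\to\Loc N \]
has exact algebraisations for all large $n$. So it is exact, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{AllReps}] Combine Theorem \ref{Comonadic} with the duality of \cite[Theorem 6.3]{ST}. The quasi-inverse provided by Beck's theorem sends $(\cM,\theta)$ to the equaliser of $\Gamma\theta$ and $\eta_{\Gamma\cM}$. This is the module in the statement.
\end{proof}

\subsection{Families of infinitesimal characters}
Let $\Sigma\subset Z_X$ be the multiplicative set generated by all $\delta_k$ with $k\geq0$.

\begin{defn}\label{Negligible} An object $M$ of $\cC_G^+$ is \emph{negligible} if each $M_n$ is killed by an element of $\Sigma$, which may depend on $n$. An object $\cM$ of $\cC_{\bX/G}(\tD)$ is \emph{negligible} if the same holds for the coadmissible module $\cM(\bU)$, for each $\bU$ in a finite good covering.
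\end{defn}

By Proposition \ref{Local}(c), this does not depend on the covering. The negligible objects form Serre subcategories.

\begin{proof}[Proof of Theorem \ref{Families}]
The functors $\Gamma$ and $\Loc^+$ are $Z_X$-linear, so they preserve dominant objects and regular dominant objects. Passage to level $n$ and algebraisation are also $Z_X$-linear. Note that a $Z_X$-module on which all $\delta_k$ with $k\geq1$ act invertibly is zero if its localisations at all dominant primes are zero. The same holds with $k\geq0$ and regular dominant primes.

(a) Let $\cM$ and $M$ be dominant, and let $n$ be large. By Proposition \ref{DomPrime}(a), $H^i(X,\cM_n^\alg)=0$ for $i>0$. So $H^i(\bX,\cM)=0$ by Theorem \ref{Proper}, and $\Gamma$ is exact on dominant sheaves. By Propositions \ref{DomPrime}(b) and \ref{Dictionary}, the unit $M\to\Gamma\Loc^+M$ is an isomorphism at each level, and hence is an isomorphism. It follows that $\Gamma$ kills the kernel and cokernel of the counit. So $\Gamma$ and $\Loc^+$ are mutually inverse modulo the kernel of $\Gamma$.

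(b) If $\cM$ is regular dominant, the counit $\Loc^+\Gamma\cM\to\cM$ algebraises to an isomorphism at each large level, by Propositions \ref{DomPrime}(c) and \ref{Dictionary}. So it is an isomorphism. The unit is an isomorphism by (a).

(c) Since $M_n$ is finitely generated over $A_n$, the module $M$ is negligible if and only if $\Sigma^{-1}M_n=0$ for all large $n$. Similarly, $\cM$ is negligible if and only if $\Sigma^{-1}\cM_n^\alg=0$ for all large $n$. Indeed, in that case a single element of $\Sigma$ kills the finitely many sections that generate some twist $\cM_n(k)$.

Thus a morphism has negligible kernel and cokernel precisely when, at each large level, it becomes an isomorphism after algebraising and inverting $\Sigma$. The functors $\Gamma$ and $\Delta^+$ commute with $\Sigma^{-1}$. So $\Gamma$ and $\Loc^+$ preserve this class of morphisms, and induce functors between the quotient categories. The unit and counit belong to this class by Proposition \ref{DomPrime}(b,c). Hence the induced functors are mutually inverse.
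\end{proof}

\begin{rmk} For algebraic weights on the full flag variety, the hypothesis in Theorem \ref{Families}(b) is necessary. If $\mu$ is a character of the torus, then the line bundle $\cO(\mu)=\cO(\mu)\hot K$ is a non-zero object of $\cC_{\bX/G}(\tD)$, killed by $\fq_{\mu+\rho}$. It has no global sections unless $\mu+\rho$ is regular dominant.
\end{rmk}

\subsection{Arbitrary infinitesimal characters}
\begin{proof}[Proof of Theorem \ref{AnyChar}]
Order $K$ as in Remark \ref{Order}, and choose $\lambda$ in the given orbit with $\lambda(\alpha^\vee)\geq0$ for all $\alpha\in\Phi^+$. Let $P$ be the standard parabolic subgroup attached to the simple roots $\alpha$ with $\lambda(\alpha^\vee)=0$.

For $\alpha\in\Phi^+\setminus\Phi_P$, the coroot $\alpha^\vee$ involves a simple coroot on which $\lambda$ is positive. So $\lambda(\alpha^\vee)>0$. Hence the stabiliser of $\lambda$ is $W_P$, and $\delta_k(\lambda)\neq0$ for all $k\geq0$. Every object killed by $\fq_\lambda^r$ is therefore regular dominant. By Theorem \ref{Families}(b) and $Z_X$-linearity, $\Gamma$ is an equivalence between the objects of $\cC_{\bX/G}(\tD)$ and of $\cC_G^+$ that are killed by $\fq_\lambda^r$.

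Finally, the completions of $Z=S(\fr t)^W$ at $\fm_\lambda$ and of $Z_X=S(\fr t)^{W_P}$ at $\fq_\lambda$ coincide. Both are the ring of $W_P$-invariants in the completion of $S(\fr t)$ at $\lambda$. So $Z/\fm_\lambda^r\cong Z_X/\fq_\lambda^r$. An object of $\cC_G^+$ killed by $\fq_\lambda^r$ is thus the same as an object of $\cC_G$ killed by $\fm_\lambda^r$.
\end{proof}

\end{document}
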